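\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}
\title{Porous media equations with branching noise\\ as scaling limits of repelling particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Critically branching particles on the line with a short-range, positive definite repulsion are shown to converge to the porous medium equation with square-root space-time white noise, and this equation is shown to be well-posed in law. The convergence, predicted by Dareiotis, Gerencs\'er and Gess, holds if the potential has a corner at the origin or if offspring are displaced at birth. Otherwise it fails, and the limit is purely atomic. The main tool is an entropy built from the gaps between neighbouring particles.
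\end{abstract}

\section{Introduction}

This article is about the equation
\begin{equation}\label{eq:main}
\partial_t u=\kappa\,\partial_x^2(u^m)+c\sqrt u\,\xi
\end{equation}
for a nonnegative function $u$ on $[0,\infty)\times\R$, and about its derivation from particle systems. Here $\xi$ is space-time white noise, $m\in(1,\infty)$, $\kappa,c>0$, and the initial condition is a finite measure.

For $m=1$, equation \eqref{eq:main} describes the density of super-Brownian motion \cite{KS88}. Its uniqueness in law and its derivation from branching random walks are classical, and they rest on the independence of different families \cite{Per02}. For $m>1$ the motion depends on the local density and this independence is lost. Dareiotis, Gerencs\'er and Gess \cite{DGG21} constructed weak solutions of porous media equations with multiplicative white noise on an interval, for a class of coefficients that includes the square root. They motivated this case by a system of about $N$ critically branching particles that interact through a fixed, compactly supported potential. A formal computation suggested to them that, when time is sped up by $N$ and space is contracted by $N^{2/3}$, the empirical measure converges to \eqref{eq:main} with $m=2$ and $\kappa=1/2$. To our knowledge, neither this limit nor uniqueness for \eqref{eq:main} has been established.

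The existing limit theorems treat local nonlinear diffusion and branching noise separately. If the range of the interaction is macroscopic, the limit is a superprocess with nonlocal coefficients \cite{MR93,EKLRT24}. If the range shrinks and there is no branching, one obtains the deterministic porous medium equation; see \cite{Oel90,LM01,BE23} and, most recently, \cite{Mod26}. The local limits for populations in \cite{EKLRT24} are also deterministic. White noise does survive in the recent work \cite{LXY26}, where the branching rate depends on the local density, but there the particles perform independent random walks and the leading operator is linear.

Our main result, Theorem \ref{thm:limit}, determines the limit in the scaling of \cite{DGG21} for repulsive, positive definite potentials. It allows any critical offspring law with finite, nonzero variance and arbitrary initial measures. The answer depends on whether siblings can separate. If the potential has a corner at the origin, or if offspring are displaced from their parent, the prediction of \cite{DGG21} is correct. If the potential is smooth and offspring are born at the position of their parent, the prediction is false, and the limit does not move at all. The same theorem derives \eqref{eq:main} for every $m>1$ from a nearest-neighbour system. Theorem \ref{thm:wellposed} shows that \eqref{eq:main} is well-posed in law.

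The difficulty is to identify the nonlinear term. The motion is deterministic, and we have no equilibrium measure to compare with. The usual source of compactness in nonlocal-to-local limits is the dissipation of $\int u\log u$ \cite{LM01}, but with white noise the It\^o correction of this functional is infinite. We use instead the sum of the logarithms of the inverse gaps between neighbours. Entropies of this kind are known from deterministic particle schemes, see for example \cite{DIS}. Branching makes this one diverge as well. Our main observation is that the divergence is too slow, by a factor $N^{-1/3}\log N$, to prevent the density from being nearly constant on the scale of the interaction.

To pass from that scale to the macroscopic one we use a functional of $H^{-1}$ type, an idea due to Varadhan \cite{Var91}. These two steps play the roles of the one-block and two-block estimates of \cite{GPV88}. For uniqueness we adapt the method of Dawson and Li \cite{DL12} and Xiong \cite{Xio13}, who write an equation for the distribution function and apply the argument of Yamada and Watanabe \cite{YW71} to it.

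Section \ref{sec:model} describes the particles, and Section \ref{sec:results} contains the statements. The estimates on the particle system are proved in Section \ref{sec:apriori} and used in Section \ref{sec:limit} to identify the limit points. Uniqueness is proved in Section \ref{sec:unique}.

\subsection{The particle system}\label{sec:model}

A configuration consists of finitely many points $X_1\le\dots\le X_n$ in $\R$. We write $\nu=\sum_i\delta_{X_i}$ and call $g_k=X_{k+1}-X_k$ the $k$-th gap. Each particle dies at rate one. A particle that dies at $X$ is replaced by $K$ offspring at $X+\eta_1,\dots,X+\eta_K$, where the $\eta_l$ are copies of a random variable $\eta$. All these variables are independent, and after each such event the particles are relabelled in increasing order. Between the events they move according to
\begin{equation}\label{eq:ode}
\dot X_k=\Pi_{k-1}-\Pi_k,\qquad \Pi_0=\Pi_n=0,
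\end{equation}
where $\Pi_k\ge0$ is the force transmitted across the $k$-th gap. We study two models.

\begin{itemize}
\item[(P)] \emph{Pair potential.} Given an even function $V$, put $F=-V'$ on $[0,\infty)$ and
\[
\Pi_k=\sum_{i\le k<j}F(X_j-X_i).
\]
For distinct particles, \eqref{eq:ode} then reads $\dot X_k=-\sum_{j\ne k}V'(X_k-X_j)$. This is the system of \cite[Sec.~1.1]{DGG21}, with the repulsive sign, which matches the nonlocal equation written there. In this model we set $m=2$ and $\kappa=1/2$.
\item[(N)] \emph{Nearest neighbours.} Given $m>1$ and $\kappa>0$, put $\Pi_k=\kappa g_k^{-m}$. Without branching, this is a standard discretisation of the porous medium equation, see \cite{DM26}.
\end{itemize}
The rescaled empirical measure is
\[
\mu^N_t=\frac1N\sum_i\delta_{\eps X_i(Nt)},\qquad \eps=N^{-\frac m{m+1}}.
\]
The typical density of particles before rescaling is $\lambda=N\eps=N^{1/(m+1)}$. Note that $\eps=\lambda^{-m}$ and $N\eps^2\to0$. In model (P) we have $\eps=N^{-2/3}$ and $\lambda=N^{1/3}$.

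\subsection{Notation}

The space of finite nonnegative measures on $\R$, with the weak topology, is denoted by $\cM$. We write $\scal{\mu,\varphi}=\int\varphi\,d\mu$ and $|\mu|=\scal{\mu,1}$. The norm of $L^p(\R)$ is $\|\cdot\|_p$, and $\hat f(p)=\int e^{-ipx}f(x)\,dx$. We fix a smooth even probability density $\rho$ supported in $[-1,1]$ and put $\rho_h=h^{-1}\rho(\cdot/h)$. Finally, $\log_+=\max(\log,0)$.

\section{Formulation and main results}\label{sec:results}

\begin{definition}\label{def:weak}
A \emph{weak solution} of \eqref{eq:main} with initial condition $\mu_0\in\cM$ is a continuous adapted $\cM$-valued process $\mu$, defined on some filtered probability space and started from $\mu_0$, with the following two properties. Almost surely, $\mu_t(dx)=u(t,x)\,dx$ for almost every $t$, where $u\in L^{m+1}([0,T]\times\R)$ for all $T$. For every $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{eq:mp}
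M_t(\varphi)=\scal{\mu_t,\varphi}-\scal{\mu_0,\varphi}-\kappa\int_0^t\!\!\int u^m\varphi''\,dx\,ds
\end{equation}
is a continuous local martingale with quadratic variation $c^2\int_0^t\scal{\mu_s,\varphi^2}\,ds$.
\end{definition}

This is the usual martingale formulation of \eqref{eq:main}, with the integrability required in \cite{DGG21}. If we set $\kappa=0$ in \eqref{eq:mp} and do not ask for a density, we obtain the Dawson--Watanabe superprocess without spatial motion. We call it the \emph{frozen process}. Its law is unique \cite[Sec.~II.5]{Per02}, and for $\varphi\ge0$
\[
\E e^{-\scal{\mu_t,\varphi}}=\exp\Big(-\Big\langle\mu_0,\frac{\varphi}{1+c^2t\varphi/2}\Big\rangle\Big).
\]
At each $t>0$ it therefore consists of a Poisson number of atoms.

\begin{assumption}\label{as:branching}
The offspring number $K$ has mean $1$ and variance $c^2\in(0,\infty)$. The displacement $\eta$ is centred and has finite variance. Either $\eta=0$ almost surely, or $\eta$ has a bounded density.
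\end{assumption}

\begin{assumption}\label{as:V}
In model (P), the function $V$ is even, continuous, supported in $[-1,1]$ and nonincreasing on $[0,\infty)$, with $\int V=1$ and $\hat V\ge0$. On $[0,\infty)$ it has a Lipschitz derivative, and its second derivative has bounded variation. We put $a=F(0)=-V'(0+)\ge0$.
\end{assumption}

An example with $a=0$ is the convolution square of a smooth, even, unimodal probability density supported in $[-\frac12,\frac12]$. An example with $a>0$ is $\frac32(1-|x|)_+^2$.

Let us check that the dynamics are well defined, also when particles coincide. In model (P) we have $V''=G-2a\delta_0$, where $G$ is even, of bounded variation and supported in $[-1,1]$. Equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:odeP}
\dot X_k=a(2k-n-1)-\sum_j\int_0^{X_k-X_j}G(r)\,dr,
\qquad\text{so that}\qquad
\dot g_k=2a-\int_{X_k}^{X_{k+1}}G*\nu .
\end{equation}
This is a Lipschitz system on $\R^n$. Since $|\dot g_k-2a|\le n\|G\|_\infty|g_k|$, it preserves the order, and positive gaps stay positive. Coinciding particles separate at once if $a>0$, and stay together if $a=0$.

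In model (N), \eqref{eq:ode} is the gradient flow of the convex function $\frac\kappa{m-1}\sum_kg_k^{1-m}$. By \cite[Thm~3.2]{Bre73} it has a unique continuous solution from any configuration, and all gaps are positive at positive times. This solution is absolutely continuous, because $\Pi_k=-\frac d{dt}\sum_{i\le k}X_i$ is nonnegative and hence integrable.

\begin{theorem}\label{thm:limit}
Let Assumptions \ref{as:branching} and \ref{as:V} hold, and take deterministic initial configurations such that $\mu^N_0\to\mu_0$ in $\cM$. Then $\mu^N$ converges in law in $D([0,\infty),\cM)$ to the following process started from $\mu_0$.
\begin{itemize}
\item[(i)] In model (P), if $a>0$ or $\eta$ has a bounded density, the limit is the weak solution of
\[
\partial_tu=\tfrac12\partial_x^2(u^2)+c\sqrt u\,\xi .
\]
\item[(ii)] In model (P), if $a=0$ and $\eta=0$, the limit is the frozen process.
\item[(iii)] In model (N), the limit is the weak solution of \eqref{eq:main}.
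\end{itemize}
\end{theorem}

The next result justifies speaking of \emph{the} weak solution. We write $Y_t(x)=\mu_t((-\infty,x])$.

\begin{theorem}\label{thm:wellposed}
Let $m>1$ and $\kappa,c>0$. For every $\mu_0\in\cM$, equation \eqref{eq:main} has a weak solution, and its law is unique. The solutions started from $\mu_0$ and $\tilde\mu_0$ can be coupled so that
\begin{equation}\label{eq:contraction}
\E\|Y_t-\tilde Y_t\|_1\le\|Y_0-\tilde Y_0\|_1\qquad\text{for all }t\ge0.
\end{equation}
\end{theorem}

\begin{remark}
All the particles may start at the origin. In case (i), a population of size $N$ then spreads over a distance of order $N^{2/3}$ in time of order $N$. Without repulsion, the displacements would spread it over a distance of order $N^{1/2}$.
\end{remark}

\begin{remark}
The reason for (ii) is genealogical. Members of one family never separate, and only finitely many families survive to a macroscopic time. Wang \cite{Wan97} found the same mechanism for superprocesses in a Brownian medium. Very little is needed to remove this obstruction, since only the logarithm of the bound on the density of $\eta$ enters the proof. Thus (i) remains true for displacements $\delta_N\eta$ with $\delta_N\le1$ and $\log(1/\delta_N)=o(N^{1/3})$. Indeed, $\log N$ is then replaced by $\log(N/\delta_N)$ in Lemma \ref{lem:entropy} and in \eqref{eq:rate}, where it suffices to let $R\to\infty$ slowly.
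\end{remark}

\begin{remark}
We do not treat potentials for which $\hat V$ takes negative values. For these, constant densities are linearly unstable under the mean-field dynamics. Nor do we claim pathwise uniqueness for \eqref{eq:main} with a given $\xi$, which by the preprint \cite{SBM26} fails for $m=1$.
\end{remark}

\section{A priori estimates}\label{sec:apriori}

In this section and the next we work in the setting of Theorem \ref{thm:limit}, with $N$ large. Fix $T>0$ and $L>\sup_N|\mu_0^N|$, and put
\[
\tau=T\wedge\inf\{t:|\mu^N_t|>L\}.
\]
The total mass is a nonnegative martingale, so $\P(\tau<T)\le|\mu^N_0|/L$. Before time $\tau$ there are $n\le LN$ particles. Constants $C$ may depend on the model, on $T$ and on $L$, but not on $N$ or on the parameters $h,A,R$ used below.

Let $x_k=\eps X_k(Nt)$. We define the \emph{pressure} $P$ and its average $S$ over the particles by
\[
P(t,x)=\eps\Pi_k\quad\text{for }x\in(x_k,x_{k+1}),\qquad S(t)=\frac\eps N\sum_k\Pi_k,
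\]
with $P=0$ outside $[x_1,x_n]$. Between branchings $\dot x_k=N\eps(\Pi_{k-1}-\Pi_k)$, and summation by parts gives
\begin{equation}\label{eq:flux}
\frac d{dt}\scal{\mu^N_t,\varphi}=\int P\varphi''\,dx .
\end{equation}
Each particle branches at rate $N$. A branching at $x$ adds $\zeta_x/N$ to $\mu^N$, where
\[
\zeta_x=\sum_{l\le K}\delta_{x+\eps\eta_l}-\delta_x .
\]
If $\varphi$ is bounded and continuous, and $\varphi''\le B$ in the sense of distributions, then Jensen's inequality gives
\begin{equation}\label{eq:mean}
\E\scal{\zeta_x,\varphi}=\E\varphi(x+\eps\eta)-\varphi(x)\le\tfrac12B\eps^2\,\E\eta^2 .
\end{equation}

For $h\in(0,1]$ put $v=\rho_h*\mu^N$. Our aim is to replace the pressure by a function of $v$.

\begin{lemma}\label{lem:replace}
In cases (i) and (iii), for every bounded interval $J$ and every $h\in(0,1]$,
\[
\limsup_{N\to\infty}\E\int_0^\tau\|v\|_{m+1}^{m+1}\,dt\le C,\qquad
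\limsup_{N\to\infty}\E\int_0^\tau\!\!\int_J|P-\kappa v^m|\,dx\,dt\le C_J\sqrt h .
\]
\end{lemma}

The proof has two ingredients. The first is an energy estimate, which is valid in all three cases.

\begin{lemma}\label{lem:energy}
For all $A>0$ and $h\in(0,1]$,
\begin{align}
\|P\|_1&\le S/A+CA^{m-1}|\mu^N|,\label{eq:PS}\\
\E\int_0^\tau S\,dt&\le C,\label{eq:S}\\
\E\int_0^\tau S\,dt&\le\E\int_0^\tau\!\!\int Pv\,dx\,dt+Ch+CN\eps^2/h .\label{eq:KH}
\end{align}
\end{lemma}

\begin{proof}
In model (N), let $z=(N(x_{k+1}-x_k))^{-1}$ on $(x_k,x_{k+1})$, and $z=0$ elsewhere. Then
\begin{equation}\label{eq:NN}
P=\kappa z^m,\qquad S=\kappa\|z\|_{m+1}^{m+1},\qquad\|z\|_1\le|\mu^N|,
\end{equation}
and \eqref{eq:PS} follows from $z^m\le z^{m+1}/A+A^{m-1}z$. In model (P), with $d_{ij}=X_j-X_i$,
\begin{equation}\label{eq:pairs}
\|P\|_1=\eps^2\sum_{i<j}F(d_{ij})\,d_{ij},\qquad S=\frac\eps N\sum_{i<j}F(d_{ij})\,(j-i).
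\end{equation}
Only pairs with $d_{ij}\le1$ count. Those with $j-i\ge A\lambda$ contribute at most $S/A$ to $\|P\|_1$. There are at most $nA\lambda$ other pairs, and they contribute at most $C\eps^2nA\lambda=CA|\mu^N|$. This proves \eqref{eq:PS}.

Next put $\Gamma(x)=\frac12(|\cdot|*\rho_h)(x)-\frac12|x|$, so that $0\le\Gamma\le h/2$ and $\Gamma''=\rho_h-\delta_0$. Consider
\[
Q=\iint\Gamma(x-y)\,\mu^N(dx)\,\mu^N(dy)
=\frac12\big\langle\mu^N,|\cdot|*\rho_h*\mu^N\big\rangle-\frac1{N^2}\sum_k(2k-n-1)x_k .
\]
We apply \eqref{eq:flux} to the first term and sum by parts in the second. Between branchings this gives
\[
\dot Q=2\int Pv\,dx-2S .
\]
A branching at $x$ changes $Q$ by
\[
\frac2N\scal{\zeta_x,\Gamma*\mu^N}+\frac1{N^2}\scal{\zeta_x,\Gamma*\zeta_x}.
\]
Before $\tau$ we have $(\Gamma*\mu^N)''\le v\le C/h$. By \eqref{eq:mean}, the mean of this change is at most $C\eps^2/(Nh)+Ch/N^2$. Branchings occur at total rate at most $LN^2$. Since $Q\ge0$ and $Q(0)\le Ch$, we obtain
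\begin{equation}\label{eq:Q}
\E\int_0^\tau\Big(2S-2\int Pv\,dx\Big)dt\le Ch+CN\eps^2/h .
\end{equation}
For $h=1$ we have $v\le L\|\rho\|_\infty$. By \eqref{eq:PS} with $A=2L\|\rho\|_\infty$, the integrand is then at least $S-C$, which proves \eqref{eq:S}. Both terms on the left of \eqref{eq:Q} are therefore integrable for every $h$, and \eqref{eq:KH} follows.
\end{proof}

The second ingredient says that \eqref{eq:NN} holds approximately for the pair potential too.

\begin{lemma}[Local equilibrium]\label{lem:LE}
In cases (i) and (iii) there are numbers $\beta_N\to0$ and nonnegative random functions $z=z^N(t,x)$ with $\|z\|_1\le|\mu^N|$ such that
\begin{equation}\label{eq:LE1}
S\ge(\kappa-\beta_N)\|z\|_{m+1}^{m+1}
\end{equation}
for almost every $t$, and such that for every $h$
\begin{equation}\label{eq:LE2}
\lim_{N\to\infty}\E\int_0^\tau\big(\|P-\kappa z^m\|_1+\|v-\rho_h*z\|_\infty\big)\,dt=0 .
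\end{equation}
\end{lemma}

In case (iii) this follows from \eqref{eq:NN}. Indeed, the distribution functions of $\mu^N$ and $z\,dx$ differ by at most $1/N$, so $\|v-\rho_h*z\|_\infty\le\|\rho_h'\|_1/N$. Case (i) is proved in Section \ref{sec:LE}.

\begin{proof}[Proof of Lemma \ref{lem:replace}]
Fix $h$, and let $o(1)$ refer to $N\to\infty$. By \eqref{eq:S} and \eqref{eq:LE1} we have $\E\int_0^\tau\|z\|_{m+1}^{m+1}dt\le C$. Before $\tau$, the functions $v$ and $\rho_h*z$ are bounded by $C/h$ and have integral at most $L$. Hence \eqref{eq:LE2} and Jensen's inequality give
\begin{equation}\label{eq:jensen}
\E\int_0^\tau\|v\|_{m+1}^{m+1}\,dt\le\E\int_0^\tau\|z\|_{m+1}^{m+1}\,dt+o(1),
\end{equation}
which proves the first claim. Inserting \eqref{eq:LE1} and \eqref{eq:LE2} into \eqref{eq:KH}, we get
\begin{equation}\label{eq:twoblock}
\E\int_0^\tau\!\!\int(z^{m+1}-z^mv)\,dx\,dt\le Ch+o(1).
\end{equation}
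For $z,v\ge0$ we have
\[
z^{m+1}-z^mv-\frac{z^{m+1}-v^{m+1}}{m+1}=\int_v^z(z^m-r^m)\,dr\ge2^{-m-1}(z-v)^2(z+v)^{m-1}.
\]
To see the inequality, keep only those $r$ that lie between $v$ and $(z+v)/2$, and use $|z^m-r^m|\ge|z-r|\max(z,r)^{m-1}$. Together with \eqref{eq:jensen} and \eqref{eq:twoblock}, this yields
\[
\E\int_0^\tau\!\!\int(z-v)^2(z+v)^{m-1}\,dx\,dt\le Ch+o(1).
\]
Now $|z^m-v^m|\le m|z-v|(z+v)^{m-1}$, and $\E\int_0^\tau\!\int_J(z+v)^{m-1}dx\,dt\le C_J+o(1)$ by the bounds in $L^{m+1}$. The second claim follows from the Cauchy--Schwarz inequality and \eqref{eq:LE2}.
\end{proof}

\subsection{Local equilibrium for the pair potential}\label{sec:LE}

Here we work in case (i) and in the unscaled variables. Put $U(x)=-xV'(x)=|x|F(|x|)$, which is an even Lipschitz function. We measure the distance of a configuration from equilibrium by
\[
\cD(\nu)=\|V'*\nu\|_2^2+\|(U-V)*\nu\|_2^2 .
\]
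Both kernels have integral zero. If the configuration oscillated on the scale of the interaction, $\cD$ could be of order $\lambda^2/\eps=N^{4/3}$. The next lemma shows that on average it is at most of order $N\log N$.

\begin{lemma}\label{lem:entropy}
In case (i), $\displaystyle\E\int_0^{N\tau}\cD(\nu_s)\,ds\le CN^2\log N$.
\end{lemma}

\begin{proof}
\emph{Step 1: exceptional gaps.} We declare some gaps \emph{exceptional}, denote their number by $b$, and show that
\begin{equation}\label{eq:b}
\E\int_0^{N\tau}b\,ds\le CN .
\end{equation}
Note that the expected numbers of deaths and of births up to time $N\tau$ are at most $LTN^2$.

If $a=0$, a gap is exceptional if both its endpoints are initial particles that have not yet died. Then \eqref{eq:b} holds because there are at most $LN$ initial particles, each with mean lifetime one. In this case $\eta$ has a density, so almost surely all other gaps are positive.

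If $a>0$, a gap is exceptional if it is shorter than $\theta=a/(LN\|G\|_\infty)$. By \eqref{eq:odeP}, such a gap grows at speed at least $a$. The quantity $\sum_k(\theta-g_k)_+$ therefore decreases at rate at least $ab$ between branchings. It is at most $LN\theta$ initially, it does not increase when a particle is removed, and it increases by at most $2\theta$ when a particle is added. Thus $a\,\E\int_0^{N\tau}b\,ds\le LN\theta+2\theta LTN^2$, which gives \eqref{eq:b}.

\emph{Step 2: a density built from the gaps.} Let $\cA$ be the set of $k$ for which the $k$-th gap is not exceptional and $g_k<1$. Put
\[
f=\sum_{k\in\cA}g_k^{-1}\one_{(X_k,X_{k+1})}.
\]
Let $\chi$ have bounded variation and be supported in $[-1,1]$. Then
\[
\chi*(\nu-f)(x)=\sum_{k\in\cA}\frac1{g_k}\int_{X_k}^{X_{k+1}}\big(\chi(x-X_k)-\chi(x-y)\big)\,dy+\sum_{k\notin\cA}\chi(x-X_k).
\]
The first sum is bounded by the total variation of $\chi$. In the second sum, $b$ indices belong to exceptional gaps. The others have $g_k\ge1$ or $k=n$, so the corresponding points $X_k$ are at mutual distance at least $1$, and at most three of them contribute. Since also $\|f\|_1\le n$, we get
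\begin{equation}\label{eq:fnu}
\|\chi*(\nu-f)\|_\infty\le C_\chi(1+b),\qquad\|\chi*(\nu-f)\|_1\le C_\chi n .
\end{equation}
Define
\[
D(f)=2a\|f\|_2^2-\int f\,(G*f)\,dx=\frac1{2\pi}\int p^2\,\hat V(p)\,|\hat f(p)|^2\,dp .
\]
We have $0\le\hat V\le1$ and $|\hat V''|\le1$. By Taylor's formula, a nonnegative function with this bound on its second derivative satisfies $(\hat V')^2\le2\hat V$. The Fourier transforms of $V'$ and $U-V$ are $ip\hat V$ and $p\hat V'$, so $\cD(f)\le3D(f)$. By \eqref{eq:fnu},
\begin{equation}\label{eq:DD}
\cD(\nu)\le6D(f)+Cn(1+b).
\end{equation}

\emph{Step 3: the entropy.} Put
\[
H=\sum_{k\text{ not exceptional}}\log_+\frac1{g_k}\quad\text{if }a=0,\qquad
H=\sum_k\log_+\frac1{\max(g_k,\theta)}\quad\text{if }a>0 .
\]
In both cases $H\ge0$ and $H(0)\le CN\log N$. At almost every time between branchings, \eqref{eq:odeP} and \eqref{eq:fnu} give
\begin{equation}\label{eq:Hdot}
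\dot H=-\sum_{k\in\cA}\frac{\dot g_k}{g_k}=-2a\|f\|_2^2+\int f\,(G*\nu)\,dx\le-D(f)+Cn(1+b).
\end{equation}

We regard a branching as the removal of the parent followed by $K$ insertions. A removal deletes an outermost gap or merges two gaps, and it does not increase $H$. When $a=0$, this uses that if the merged gap is not exceptional, then one of the two shorter gaps it replaces was not exceptional either.

If $a>0$, an insertion increases $H$ by at most $2\log(1/\theta)\le C\log N$. If $a=0$, it increases $H$ by at most $2\log_+(1/d)$, where $d$ is the distance from the new particle to the nearest of those already present. There are at most $LN+K$ of these. Conditionally on $K$ and on their positions, the new particle has a bounded density, so $\P(d<r)\le C(LN+K)r$. The conditional mean of $\log_+(1/d)$ is thus at most $C\log(2+LN+K)$. In both cases, one branching increases $H$ by at most $C\log N$ in conditional mean.

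We integrate \eqref{eq:Hdot}, add the jumps and use \eqref{eq:b}. This gives
\[
\E\int_0^{N\tau}D(f)\,ds\le H(0)+CN\,\E\int_0^{N\tau}(1+b)\,ds+CN^2\log N\le CN^2\log N .
\]
The claim follows from \eqref{eq:DD}.
\end{proof}

The next lemma is deterministic. It shows that $\cD$ controls the force. Put $w=V*\nu$, and let $\Pi(x)=\Pi_k$ for $x\in(X_k,X_{k+1})$, with $\Pi=0$ outside $[X_1,X_n]$.

\begin{lemma}\label{lem:virial}
There are constants $C$ and $R_0$, depending only on $V$, with the following property. For every configuration and every $R\ge R_0$ there is a function $0\le\bar z\le w$ such that
\begin{gather}
\sum_k\Pi_k\ge\Big(\frac12-\frac CR\Big)\|\bar z\|_3^3,\label{eq:vir1}\\
\|\Pi-\tfrac12\bar z^2\|_1+\|w-\bar z\|_2^2\le\frac CR\|\bar z\|_2^2+CR^8\cD(\nu).\label{eq:vir2}
\end{gather}
\end{lemma}

\begin{proof}
Let $R\ge2$, and set
\[
e(x)=\operatorname*{ess\,sup}_{|y-x|<2R}\big(|V'*\nu(y)|+|(U-V)*\nu(y)|\big).
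\]

\emph{Step 1: a pointwise estimate.} Fix $x$ and abbreviate $w=w(x)$, $e=e(x)$ and $\bar w=w+Re$. For $|y-x|<2R$,
\begin{equation}\label{eq:flat}
|w(y)-w|\le2Re,\qquad|U*\nu(y)-w|\le3Re .
\end{equation}
Since $V$ is bounded below near $0$, each interval of length at most $2$ in this window contains at most $C\bar w$ particles. In particular, $J=[x-R,x+R]$ satisfies $\nu(J)\le CR\bar w$.

By \eqref{eq:odeP}, the velocity $\Pi_{k-1}-\Pi_k$ lies between the two one-sided limits of $-V'*\nu$ at $X_k$. So $|\Pi_{k-1}-\Pi_k|\le e$ whenever $X_k\in J$. It follows that the values of $\Pi$ on $J$, and the numbers $\Pi_k$ with $X_k\in J$, differ from the mean of $\Pi$ over $J$ by at most $e\,\nu(J)\le CRe\bar w$.

To compute this mean, compare
\begin{align*}
\int_J\Pi\,dy&=\sum_{i<j}F(d_{ij})\,\big|J\cap[X_i,X_j]\big|,\\
\frac12\int_JU*\nu\,d\nu&=\sum_{i<j}F(d_{ij})\,d_{ij}\,\frac{\one_J(X_i)+\one_J(X_j)}2 .
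\end{align*}
The summands agree unless both particles are within distance $1$ of the same endpoint of $J$. The two expressions therefore differ by $O(\bar w^2)$. Similarly, since $\int V=1$,
\[
\nu(J)=\int_Jw(y)\,dy+O(\bar w)=2Rw+O(R^2e+\bar w).
\]
With \eqref{eq:flat} we get $\int_J\Pi\,dy=Rw^2+O(R^2e\bar w+\bar w^2)$. Dividing by $2R$ and using Young's inequality, we conclude that for almost every $x$ and all $k$ with $|X_k-x|\le1$,
\begin{equation}\label{eq:pointwise}
\big|\Pi(x)-\tfrac12w(x)^2\big|+\big|\Pi_k-\tfrac12w(x)^2\big|\le C\big(w(x)^2/R+R^3e(x)^2\big).
\end{equation}
The bound on the first term holds whether or not such a $k$ exists.

\emph{Step 2: the choice of $\bar z$.} Put $\bar z=w\one_{\{R^2e\le w\}}$. Where $\bar z>0$, the right-hand side of \eqref{eq:pointwise} is at most $C\bar z^2/R$. Since all $\Pi_k$ are nonnegative,
\[
\sum_k\Pi_k=\int\sum_kV(x-X_k)\Pi_k\,dx\ge\Big(\frac12-\frac CR\Big)\int\bar z^3\,dx,
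\]
which is \eqref{eq:vir1}. Where $\bar z=0$ we have $w\le R^2e$. Hence \eqref{eq:pointwise} also gives
\begin{equation}\label{eq:vir3}
\|\Pi-\tfrac12\bar z^2\|_1+\|w-\bar z\|_2^2\le C\|\bar z\|_2^2/R+CR^4\|e\|_2^2 .
\end{equation}

\emph{Step 3: the bound on $e$.} Let $\chi$ be $V'$ or $U-V$. Then $\chi'\le C\one_{[-1,1]}$ in the sense of distributions, so $(\chi*\nu)'\le C\nu([y-1,y+1])$. Take $\alpha\in(0,1]$. We bound $\chi*\nu(y)$ from above by averaging over $(y-\alpha,y)$, and from below by averaging over $(y,y+\alpha)$. For almost every $y$ this gives
\[
|\chi*\nu(y)|\le\alpha^{-1/2}\|\chi*\nu\|_{L^2(y-1,y+1)}+C\alpha\,\nu([y-2,y+2]).
\]
Moreover, $\nu([y-2,y+2])\le\int_{y-3}^{y+3}w\le C\|w\|_{L^2(y-3,y+3)}$. We take the supremum over $|y-x|<2R$, square, and integrate in $x$, to get
\[
\|e\|_2^2\le CR\big(\alpha^{-1}\cD(\nu)+\alpha^2\|w\|_2^2\big).
\]
Choose $\alpha=R^{-3}$ and use $\|w\|_2^2\le\|\bar z\|_2^2+R^4\|e\|_2^2$. For $R$ large the last term can be absorbed, and we obtain
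\[
R^4\|e\|_2^2\le CR^8\cD(\nu)+C\|\bar z\|_2^2/R .
\]
Inserting this into \eqref{eq:vir3} proves \eqref{eq:vir2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:LE} in case (i)]
Apply Lemma \ref{lem:virial} to $\nu_{Nt}$ with $R=N^{1/30}$, and put $z(t,x)=\lambda^{-1}\bar z(x/\eps)$. With $V_\eps=\eps^{-1}V(\cdot/\eps)$ we have
\[
\lambda^{-1}w(x/\eps)=V_\eps*\mu^N_t(x),\qquad\lambda^{-2}\Pi(x/\eps)=P(t,x).
\]
Thus $\|z\|_1\le|\mu^N|$. Since $\lambda^3=N$, inequality \eqref{eq:vir1} becomes \eqref{eq:LE1} with $\beta_N=C/R$. In particular $\|z\|_2^2\le\|z\|_1+\|z\|_3^3\le L+CS$ before $\tau$.

Under the rescaling, the space-time integral of \eqref{eq:vir2} is multiplied by $\eps/(N\lambda^2)=N^{-7/3}$. By \eqref{eq:S} and Lemma \ref{lem:entropy},
\begin{equation}\label{eq:rate}
\E\int_0^\tau\big(\|P-\tfrac12z^2\|_1+\|V_\eps*\mu^N-z\|_2^2\big)\,dt\le\frac CR+CR^8N^{-1/3}\log N\longrightarrow0 .
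\end{equation}
Finally, $\|v-\rho_h*z\|_\infty\le\eps L\|\rho_h'\|_\infty+\|\rho_h\|_2\|V_\eps*\mu^N-z\|_2$, and \eqref{eq:LE2} follows.
\end{proof}

\section{Limiting procedure}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We show that $(\mu^N)$ is tight, and that every limit point is a weak solution of \eqref{eq:main} in cases (i) and (iii), and the frozen process in case (ii). The theorem then follows from the uniqueness in Theorem \ref{thm:wellposed}, whose proof does not use this section.

Let $\varphi\in C_b^2(\R)$. By \eqref{eq:flux},
\begin{equation}\label{eq:decomp}
\scal{\mu^N_t,\varphi}=\scal{\mu^N_0,\varphi}+\int_0^t\!\!\int P\varphi''\,dx\,ds+\int_0^t\scal{\mu^N_s,\varphi_N}\,ds+M^N_t(\varphi).
\end{equation}
Here $\varphi_N(x)=N\,\E\scal{\zeta_x,\varphi}$, so that $\|\varphi_N\|_\infty\le CN\eps^2\|\varphi''\|_\infty\to0$ by \eqref{eq:mean}. The martingale $M^N(\varphi)$ is the compensated sum of the jumps, and its predictable bracket grows at rate at most $C\|\varphi\|_\infty^2|\mu^N_s|$. Taking $\varphi=1$ and using Doob's inequality, we get
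\begin{equation}\label{eq:mass}
\sup_N\E\sup_{t\le T}|\mu^N_t|^2<\infty .
\end{equation}

\emph{Step 1: tightness.} Since $L$ is arbitrary, we may stop at $\tau$. By \eqref{eq:PS} with $A=s^{-1/m}$,
\begin{equation}\label{eq:modulus}
\int_t^{t+s}\|P\|_1\,dr\le s^{1/m}\Big(C+\int_0^\tau S\,dr\Big)\qquad\text{whenever }t+s\le\tau .
\end{equation}
By \eqref{eq:S}, the drift in \eqref{eq:decomp} is tight in the space of continuous paths. The martingales are tight by the Aldous--Rebolledo criterion. The jumps vanish in the limit: for $\delta>0$, the probability that some branching up to time $\tau$ has $K+1>\delta N$ is at most $LTN^2\,\P(K+1>\delta N)$, which tends to $0$ because $\E K^2<\infty$.

To control the tails, take a smooth $0\le\chi\le1$ that vanishes on $[-\frac12,\frac12]$ and equals $1$ outside $[-1,1]$, and let $\varphi=\chi(\cdot/R)$. If we replace the drift integrands in \eqref{eq:decomp} by their absolute values, we obtain a nonnegative submartingale that dominates $\scal{\mu^N,\varphi}$. Doob's inequality gives
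\[
\P\Big(\sup_{t\le\tau}\mu^N_t(\R\setminus[-R,R])>\delta\Big)\le\delta^{-1}\big(\scal{\mu^N_0,\chi(\cdot/R)}+CR^{-2}\big).
\]
This tends to $0$ as $R\to\infty$, uniformly in $N$. By Jakubowski's criterion \cite[Thm~II.4.1]{Per02}, $(\mu^N)$ is tight and its limit points are continuous. From now on let $\mu^N\Rightarrow\mu$ along a subsequence, and let $\varphi\in C_c^\infty(\R)$.

\emph{Step 2: the drift in cases (i) and (iii).} By the first bound of Lemma \ref{lem:replace} and lower semicontinuity,
\[
\E\Big[\one_{\{\sup_{t\le T}|\mu_t|<L\}}\int_0^T\|\rho_h*\mu_t\|_{m+1}^{m+1}\,dt\Big]\le C
\]
uniformly in $h$. By Fatou's lemma and weak compactness, $\mu_t(dx)\,dt$ almost surely has a density $u\in L^{m+1}([0,T]\times\R)$. Consequently $(\rho_h*\mu)^m\to u^m$ in $L^1([0,T]\times\R)$ as $h\to0$.

For fixed $h$, the process $\kappa\int_0^\cdot\!\int(\rho_h*\mu^N_s)^m\varphi''\,dx\,ds$ is a continuous functional of $\mu^N$. By the second bound of Lemma \ref{lem:replace}, its uniform distance on $[0,T]$ from $\int_0^\cdot\!\int P\varphi''\,dx\,ds$ tends to $0$ in probability as first $N\to\infty$ and then $h\to0$. Hence
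\begin{equation}\label{eq:joint}
(\mu^N,M^N(\varphi))\Rightarrow(\mu,M(\varphi)),
\end{equation}
where $M(\varphi)$ is given by \eqref{eq:mp}.

\emph{Step 3: the drift in case (ii).} Now all descendants of an initial particle occupy the same position. Fix $s>0$, and let $\ell$ be the number of initial particles that have descendants at the rescaled time $s$. A critical branching process with finite variance survives to time $Ns$ with probability at most $C/(Ns)$ \cite[Ch.~III]{AN72}, so $\E\ell\le C/s$. After time $s$ the particles form at most $\ell$ clusters of coinciding points.

Pairs within a cluster do not contribute to $\|P\|_1$ in \eqref{eq:pairs}. Two clusters of sizes $n_1,n_2$ at distance $d\le1$ contribute
\[
\text{at most }\ \eps^2F(d)\,n_1n_2\ \text{ to }\|P\|_1,\qquad
\text{at least }\ \frac\eps{2N}F(d)\,n_1n_2(n_1+n_2)\ \text{ to }S .
\]
If $n_1+n_2\ge A\lambda$, the first expression is at most $2/A$ times the second. Otherwise it is at most $CA^2\eps^2\lambda^2=CA^2\eps$. Together with \eqref{eq:modulus}, this gives
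\[
\int_0^\tau\|P\|_1\,dt\le\Big(\sqrt s+\frac2A\Big)\Big(C+\int_0^\tau S\,dt\Big)+C\ell^2A^2\eps .
\]
Let $N\to\infty$, then $A\to\infty$ and $s\to0$. By \eqref{eq:S}, the left-hand side tends to $0$ in probability. So \eqref{eq:joint} holds with $\kappa=0$ in \eqref{eq:mp}.

\emph{Step 4: the martingale property.} Write $M^N=M^N(\varphi)$ and take $f\in C_c^\infty(\R)$. The compensator of $f(M^N_t)$ has the density
\[
N^2\int\E_\zeta\Big[f\big(M^N_s+\tfrac1N\scal{\zeta_x,\varphi}\big)-f(M^N_s)-\tfrac1Nf'(M^N_s)\scal{\zeta_x,\varphi}\Big]\,\mu^N_s(dx),
\]
where $\E_\zeta$ averages over $\zeta_x$ only. Uniformly in $x$ we have $\E\scal{\zeta_x,\varphi}^2=c^2\varphi(x)^2+O(\eps)$. By Taylor's formula, the density differs from $\frac{c^2}2f''(M^N_s)\scal{\mu^N_s,\varphi^2}$ by at most
\[
C_{f,\varphi}\Big(\eps+\E\big[(K+1)^2\min\big(1,\tfrac{K+1}N\big)\big]\Big)|\mu^N_s| ,
\]
and the bracket tends to $0$. By \eqref{eq:joint} and \eqref{eq:mass} we may pass to the limit. Thus
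\[
f(M_t(\varphi))-\frac{c^2}2\int_0^tf''(M_s(\varphi))\scal{\mu_s,\varphi^2}\,ds
\]
is a martingale in the filtration of $\mu$. Since $f$ is arbitrary, $M(\varphi)$ is a continuous local martingale with the required quadratic variation.
\end{proof}

\section{Well-posedness through the distribution function}\label{sec:unique}

\begin{proof}[Proof of Theorem \ref{thm:wellposed}]
For existence, apply Steps 1, 2 and 4 of the previous proof to model (N), with $\eta=0$ and any critical offspring law of variance $c^2$.

For uniqueness we use the equation
\begin{equation}\label{eq:Y}
dY_t(x)=\kappa\,\partial_x\big((\partial_xY_t)^m\big)\,dt+c\int_0^{Y_t(x)}W(dt,dr),
\end{equation}
where $W$ is a white noise on $[0,\infty)^2$. For $m=1$ this is the equation of \cite{Xio13}. By a solution we mean a continuous adapted $\cM$-valued process, with a density $u$ as in Definition \ref{def:weak}, such that for all $\psi\in C_c^\infty(\R)$
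\begin{equation}\label{eq:Yweak}
\int\psi\,(Y_t-Y_0)\,dx=-\kappa\int_0^t\!\!\int u^m\psi'\,dx\,ds+c\int_0^t\!\!\int_0^\infty g_s(r)\,W(ds,dr),
\end{equation}
where $g_s(r)=\int\psi(y)\one_{r<Y_s(y)}\,dy$.

\emph{Step 1: every weak solution solves \eqref{eq:Y} for some $W$.} Since $u$ belongs to $L^1\cap L^{m+1}$ on $[0,T]\times\R$, the function $u^m$ is integrable there. By a cutoff argument, \eqref{eq:mp} extends to all $\varphi$ with $\varphi'\in C_c^\infty(\R)$. The local martingales $M(\varphi)$ define an orthogonal martingale measure $M(ds,dx)$ with intensity $c^2\mu_s(dx)\,ds$, see \cite[Ch.~2]{Wal86}. Adjoin an independent white noise $W'$, and for $g\in L^2(0,\infty)$ put
\begin{equation}\label{eq:W}
W_t(g)=\frac1c\int_0^t\!\!\int g(Y_s(x))\,M(ds,dx)+\int_0^t\!\!\int_{|\mu_s|}^\infty g(r)\,W'(ds,dr).
\end{equation}
For almost every $s$ the measure $\mu_s$ has no atoms, so $Y_s$ maps it to Lebesgue measure on $[0,|\mu_s|]$. Hence $W(g)$ has quadratic variation $t\|g\|_{L^2}^2$, and $W$ is a white noise by L\'evy's characterisation.

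By approximation with simple integrands, \eqref{eq:W} extends to predictable integrands. We apply it to the function $g_s$ from \eqref{eq:Yweak}, and put $\varphi(x)=\int_x^\infty\psi$. Then $g_s(r)=0$ for $r>|\mu_s|$. If $\mu_s$ has no atoms, then for $\mu_s$-almost every $x$ the inequality $Y_s(x)<Y_s(y)$ is equivalent to $x<y$, so that $g_s(Y_s(x))=\varphi(x)$. The last term of \eqref{eq:Yweak} therefore equals $M_t(\varphi)$. Since $\scal{\mu_t,\varphi}=\int\psi Y_t\,dx$ and $\varphi''=-\psi'$, equation \eqref{eq:Yweak} is the same as \eqref{eq:mp}.

\emph{Step 2: contraction.} Let $Y$ and $\tilde Y$ solve \eqref{eq:Y} with the same $W$. Put $Z=Y-\tilde Y$, and let $\sigma$ be the minimum of a fixed time $t$ and
\[
\inf\Big\{s:|\mu_s|+|\tilde\mu_s|+\int_0^s\!\!\int(u^{m+1}+\tilde u^{m+1})\,dx\,dr\ge L\Big\},\qquad L>|\mu_0|+|\tilde\mu_0| .
\]
For each $x$, the process $Z^h_s(x)=\rho_h*Z_s(x)$ is a semimartingale with drift $\kappa\,\partial_x\rho_h*(u^m-\tilde u^m)$. By Jensen's inequality, its quadratic variation grows at rate
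\[
c^2\int_0^\infty\big(\rho_h*(\one_{r<Y_s}-\one_{r<\tilde Y_s})(x)\big)^2\,dr\le c^2\,\rho_h*|Z_s|(x).
\]
For $\delta>0$ take the usual Yamada--Watanabe function $\Theta=\Theta_\delta\in C^2(\R)$. It is even and convex, $\Theta''$ is bounded, $\Theta(0)=0$, $|\Theta'|\le1$, $|r|\Theta''(r)\le\delta$, and $\Theta(r)\to|r|$ as $\delta\to0$.

Let $0\le\chi\in C_c^\infty(\R)$. We apply It\^o's formula to $\Theta(Z^h(x))$, multiply by $\chi(x)$ and integrate by parts in $x$. This gives
\begin{align*}
\E\int\chi\,\Theta(Z^h_\sigma)\,dx\le{}&\int\chi\,\Theta(Z^h_0)\,dx
+\frac{c^2}2\,\E\int_0^\sigma\!\!\int\chi\,\Theta''(Z^h)\,\big(\rho_h*|Z|\big)\,dx\,ds\\
&-\kappa\,\E\int_0^\sigma\!\!\int\chi\,\Theta''(Z^h)\,\big(\rho_h*(u-\tilde u)\big)\,\big(\rho_h*(u^m-\tilde u^m)\big)\,dx\,ds\\
&-\kappa\,\E\int_0^\sigma\!\!\int\chi'\,\Theta'(Z^h)\,\big(\rho_h*(u^m-\tilde u^m)\big)\,dx\,ds .
\end{align*}
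Let $h\to0$. Up to time $\sigma$, the functions $Z^h$ and $\rho_h*|Z|$ converge boundedly and almost everywhere. The mollifications of $u-\tilde u$ and $u^m-\tilde u^m$ converge in $L^{m+1}$ and $L^{(m+1)/m}$, respectively, with respect to $\P\otimes ds\otimes dx$. So all terms converge. The limit of the second line is nonpositive, because $(u-\tilde u)(u^m-\tilde u^m)\ge0$. The limit of the term with $c^2$ is at most $c^2\delta t\|\chi\|_1/2$. Since $u^m\le u+u^{m+1}$, letting $\delta\to0$ gives
\[
\E\int\chi\,|Z_\sigma|\,dx\le\int\chi\,|Z_0|\,dx+\kappa\|\chi'\|_\infty L(1+t).
\]
Now let $\chi$ increase to $1$ with $\|\chi'\|_\infty\to0$, and then let $L\to\infty$. Fatou's lemma yields \eqref{eq:contraction}. In particular, pathwise uniqueness holds for \eqref{eq:Y}.

\emph{Step 3: conclusion.} By the Yamada--Watanabe theorem in the general form of \cite[Thm~1.5]{Kur14}, weak existence and pathwise uniqueness imply that \eqref{eq:Y} has a strong solution and that the law of any solution is determined by $\mu_0$. By Step 1, weak solutions of \eqref{eq:main} are unique in law. Driving the strong solutions from $\mu_0$ and $\tilde\mu_0$ by the same $W$ gives the required coupling.
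\end{proof}

\begin{thebibliography}{99}

\bibitem{AN72} K.~B. Athreya and P.~E. Ney. \emph{Branching Processes}. Springer, 1972.

\bibitem{Bre73} H.~Brezis. \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}. North-Holland, 1973.

\bibitem{BE23} M.~Burger and A.~Esposito. Porous medium equation and cross-diffusion systems as limit of nonlocal interaction. arXiv:2202.05030.

\bibitem{DGG21} K.~Dareiotis, M.~Gerencs\'er and B.~Gess. Porous media equations with multiplicative space-time white noise. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{57} (2021). arXiv:2002.12924.

\bibitem{DL12} D.~A. Dawson and Z.~Li. Stochastic equations, flows and measure-valued processes. \emph{Ann. Probab.} \textbf{40} (2012), 813--857.

\bibitem{DIS} M.~Di Francesco, V.~Iorio and M.~Schmidtchen. The approximation of the quadratic porous medium equation via nonlocal interacting particles subject to repulsive Morse potential. Preprint, 2024.

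\bibitem{DM26} M.~Di Francesco and D.~Matthes. The Aronson--B\'enilan estimate for a Lagrangian particle discretization of the porous medium equation. arXiv:2602.06835.

\bibitem{EKLRT24} A.~M. Etheridge, T.~G. Kurtz, I.~Letter, P.~L. Ralph and T.~Tsui Ho Lung. Looking forwards and backwards: dynamics and genealogies of locally regulated populations. arXiv:2305.14488.

\bibitem{GPV88} M.~Z. Guo, G.~C. Papanicolaou and S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} \textbf{118} (1988), 31--59.

\bibitem{KS88} N.~Konno and T.~Shiga. Stochastic partial differential equations for some measure-valued diffusions. \emph{Probab. Theory Related Fields} \textbf{79} (1988), 201--225.

\bibitem{Kur14} T.~G. Kurtz. Weak and strong solutions of general stochastic models. \emph{Electron. Commun. Probab.} \textbf{19} (2014), no.~58.

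\bibitem{LXY26} P.-S. Li, J.~Xiong and X.~Yang. Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise. arXiv:2612.06210.

\bibitem{LM01} P.-L. Lions and S.~Mas-Gallic. Une m\'ethode particulaire d\'eterministe pour des \'equations diffusives non lin\'eaires. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{332} (2001), 369--376.

\bibitem{MR93} S.~M\'el\'eard and S.~Roelly. Interacting measure branching processes. Some bounds for the support. \emph{Stochastics Stochastics Rep.} \textbf{44} (1993), 103--121.

\bibitem{Oel90} K.~Oelschl\"ager. Large systems of interacting particles and the porous medium equation. \emph{J. Differential Equations} \textbf{88} (1990), 294--346.

\bibitem{Per02} E.~Perkins. Dawson--Watanabe superprocesses and measure-valued diffusions. In \emph{Lectures on Probability Theory and Statistics (Saint-Flour, 1999)}, Lecture Notes in Math. 1781. Springer, 2002.

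\bibitem{Var91} S.~R.~S. Varadhan. Scaling limits for interacting diffusions. \emph{Comm. Math. Phys.} \textbf{135} (1991), 313--353.

\bibitem{Wal86} J.~B. Walsh. An introduction to stochastic partial differential equations. In \emph{\'Ecole d'\'et\'e de probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180. Springer, 1986.

\bibitem{Wan97} H.~Wang. State classification for a class of measure-valued branching diffusions in a Brownian medium. \emph{Probab. Theory Related Fields} \textbf{109} (1997), 39--55.

\bibitem{Xio13} J.~Xiong. Super-Brownian motion as the unique strong solution to an SPDE. \emph{Ann. Probab.} \textbf{41} (2013), 1030--1054.

\bibitem{YW71} T.~Yamada and S.~Watanabe. On the uniqueness of solutions of stochastic differential equations. \emph{J. Math. Kyoto Univ.} \textbf{11} (1971), 155--167.

\bibitem{Mod26} Convergence of particle systems to the porous medium equation in the full moderate interaction regime. Preprint, arXiv:2612.15945.

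\bibitem{SBM26} Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion. Preprint, arXiv:2612.17220.

\end{thebibliography}
\end{document}
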